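\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Eo}{E_{\mathrm{out}}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Eulerian spontaneous stochasticity for the two-dimensional Navier-Stokes equations under location uncertainty}
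\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the stochastic Navier-Stokes equations in the plane when the noise intensity $\eps$ and the viscosity $\nu=O(\eps)$ vanish together. We construct a deterministic, compactly supported initial velocity, with vorticity in every $L^p$, $p<\infty$, for which \emph{every} limit is a genuinely random solution of the deterministic, unforced Euler equations. The law of the limit has no atoms on any time interval $[0,t]$. To leading order it is explicit and universal: a sequence of vortices breaks up, from small scales to large ones, at deterministic times, and their orientations are governed by one random angle. This angle is exactly uniform, whatever the non-degenerate noise and whatever the relative size of $\nu$ and $\eps$. The result covers the location uncertainty (LU) model, Lie transport noise and additive noise, and a single Brownian motion is enough. It gives a rigorous instance of the finite predictability horizon proposed by Lorenz.
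\end{abstract}

\section{Introduction}

Stochastic flow models, such as the location uncertainty (LU) model \cite{Memin} and stochastic Lie transport \cite{Holm}, are used to produce ensemble forecasts at very large Reynolds numbers. Debussche, Hug and M\'emin \cite{DHM} proved that the LU model is consistent: at fixed viscosity, its solutions approach solutions of the deterministic equations as the noise vanishes. In dimension two the limit is deterministic. In dimension three they observe that it could remain random, because uniqueness is not available. This raises a basic question. Can the spread of an ensemble really survive the removal of the noise that created it? If so, does it depend on the noise that the modeller chose?

The question goes back to Lorenz \cite{Lorenz}. He argued, on a model of two-dimensional inviscid flow, that errors at arbitrarily small scales can reach the large scales in a bounded time. Its modern form is the hypothesis of \emph{Eulerian spontaneous stochasticity}, stated in \cite[Section 2.2]{MM} as four properties of the joint limit of vanishing noise and viscosity. The laws converge; the limit is random; its realizations solve the Euler equations; and it does not depend on how the limit is taken. There is numerical evidence for vortex sheets \cite{TBM} and shell models \cite{BMEG}. There are proofs for ordinary differential equations \cite{BB} and for a discrete multiscale model \cite{MRa}. To our knowledge, no example was known in which this limit is proved to be random for the unforced fluid equations.

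A random limit requires non-uniqueness, hence unbounded vorticity \cite{Yud}. Vishik \cite{Vishik} proved non-uniqueness with $L^p$ vorticity in the presence of a singular force, see also \cite{CFMS}. Albritton, Colombo and Mescolini \cite{ACM} obtained such forced solutions as vanishing viscosity limits, from suitably perturbed data. The force was removed recently by Hou, Qin, Song and Zhang \cite{HQSZ1,HQSZ2}, by Choi \cite{Choi} and by Coiculescu \cite{Coic}. The closest work to ours is \cite{HQSZ1}. There, two-layer radial vortices with an unstable second angular mode are placed at smaller and smaller scales, and a well chosen perturbation of the finest one starts a cascade that reaches the coarse scales in finite time. Our initial datum is of the same kind, and we claim no priority for this deterministic mechanism.

Non-uniqueness does not tell which solutions a regularization selects. We prove that, from one fixed datum, every limit of the stochastic equations is random, and we compute its law to leading order. No perturbation can be chosen here. The noise acts on all scales at once, and the small vortices soon leave any perturbative regime. We must show that their debris can neither stop the cascade nor erase its random phase. The main step is therefore an asymptotic formula, with summable errors, for the complex amplitude that each vortex transmits to the next. It holds for the stochastic viscous equation, uniformly as $\eps,\nu\to0$.

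Of the four properties above, the second and third are proved in full. Convergence and universality are proved exactly for the random angle. For the velocity field they are proved up to an error that is negligible, as $t\to0$, compared with its random fluctuation. We do not prove that the whole limit law is unique, and we do not treat dimension three at fixed viscosity.

Section 2 describes the model and Section 3 states the result. Section 4 contains the analysis of one step of the cascade. The limit is taken in Section 5.

\section{The stochastic model}

In the LU framework, fluid particles move with a resolved velocity plus a random field $\eps\sum_i\sigma_i\,\dif\beta^i_t$. The $\sigma_i$ are divergence free and the $\beta^i$ are finitely or countably many independent Brownian motions. Let $a=\sum_i\sigma_i\sigma_i^{T}$ and $u_s=\frac12\nabla\cdot a$, and let $P$ be the Leray projector. After subtraction of the It\^o-Stokes drift $\eps^2u_s$, the equation of \cite{DHM} takes the form
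\begin{equation}\label{SNS}
\dif u+P(u\cdot\nabla u)\,\dif t=\nu\Delta u\,\dif t+\eps^2P\Big(\frac12\sum_i\cL_i^2u+Mu+f\Big)\dif t+\eps\sum_iP(\cL_iu+g_i)\,\dif W^i ,
\end{equation}
with $W^i=-\beta^i$, $\nu=1/R_e$, $\cL_i=\sigma_i\cdot\nabla$ and
\[
Mu=-u\cdot\nabla u_s,\qquad f=\tfrac{\eps^2}2\nabla\cdot(a\nabla u_s)+\nu\Delta u_s,\qquad g_i=P(\eps^2\sigma_i\cdot\nabla u_s-\nu\Delta\sigma_i).
\]

To address universality we study \eqref{SNS} on $[0,1]\times\R^2$ for a general matrix field $M$, a general vector field $f$, divergence-free fields $\sigma_i,g_i$, all independent of time, and
\[
\cL_iu=\sigma_i\cdot\nabla u+\kappa\sum_lu_l\nabla\sigma_i^l,\qquad\kappa\in\{0,1\}.
\]
The choice $\kappa=1$, $M=f=g_i=0$ is Stratonovich Lie transport \cite{Holm}. The choice $\sigma_i=0$ is additive noise.

\section{Preliminaries and main result}

\subsection{Spaces and assumptions}

We write $\|\cdot\|$ for the norm of $L^2(\R^2)$ and $\langle v,\Psi\rangle=\int v\cdot\Psi$, without conjugation for complex fields. Velocity fields are divergence free, and $H^{-3}$ is the dual of the divergence-free subspace of $H^3$. We set $\nabla^\perp=(-\partial_2,\partial_1)$ and $\T=\R/2\pi\mathbb Z$. The strain of a vector field is the symmetric part of its gradient.

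The fields $\sigma_i$ are fixed, while $M,f,g_i$ may depend on $(\eps,\nu)$. We make two assumptions.
\begin{itemize}
\item[(H1)] For some constant $K$, we have $0<\nu\le K\eps$ and
\[
\sum_i\big(\|\sigma_i\|_{H^{10}}^2+\|g_i\|_{H^{10}}^2\big)+\|M\|_{H^{10}}+\|f\|_{H^{10}}\le K .
\]
\item[(H2)] Either some $\sigma_i$ has non-zero strain at the origin; or all $\sigma_i$ vanish, the $g_i$ are fixed, and some $g_i$ has non-zero strain at the origin.
\end{itemize}
Multiplying $\eps$ by a constant and rescaling the coefficients, we assume $K=1$.

For $u_0\in H^1$, equation \eqref{SNS} has a unique probabilistically strong solution $u^{\eps,\nu}$, with paths in $C([0,1];H^1)\cap L^2(0,1;H^2)$. The $L^2$ theory is in \cite{MRo}. The $H^1$ regularity follows in the usual way from the enstrophy identity of Section \ref{sec:energy}, applied to Fourier truncations.

\subsection{Main result}

\begin{theorem}\label{main}
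There exist
\begin{itemize}
\item a compactly supported steady Euler flow $u_0=\sum_{k\ge k_0}u_k$, smooth outside the origin, with $\curl u_0\in L^p$ for all $p<\infty$, where the $u_k$ are radial vortices with disjoint supports;
\item times $t_k\in(0,1)$ decreasing to $0$;
\item for each $k$, smooth Euler solutions $(u_k^\theta)_{\theta\in\T}$, which are rotations of one another about the centre of $u_k$,
\end{itemize}
with the following property. Take any coefficients and any sequence $(\eps,\nu)\to0$ satisfying {\rm(H1)} and {\rm(H2)}. Then the laws of the solutions $u^{\eps,\nu}$ starting from $u_0$ are tight in $C([0,1];L^2_{\rm loc})$, and every limit $u$ in law of a subsequence satisfies:
\begin{enumerate}
\item[\rm(i)] Almost surely, $u\in L^\infty(0,1;H^1)$ is a weak solution of $\partial_tu+P(u\cdot\nabla u)=0$ with $u(0)=u_0$, and $\|\curl u(t)\|_{L^p}\le\|\curl u_0\|_{L^p}$ for $2\le p<\infty$.
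\item[\rm(ii)] There is a random variable $\Theta$, \emph{uniformly distributed} on $\T$, such that almost surely, for all $k\ge k_0$,
\begin{equation}\label{mainest}
\sup_{0\le t\le t_k}\Big\|u(t)-\sum_{j<k}u_j-u_k^\Theta(t)\Big\|\le\frac{\|u_k\|}{\sqrt k}.
\end{equation}
\item[\rm(iii)] For every $t>0$, $\Theta$ is a function of $u|_{[0,t]}$, so the law of $u|_{[0,t]}$ has no atoms. Moreover, for all $k\ge k_0$,
\begin{equation}\label{variance}
\E\,\|u(t_k)-\E u(t_k)\|^2\ge\frac{\|u_k\|^2}{\log k}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
By lower semicontinuity, \eqref{variance} also bounds from below the $\liminf$ of the variance of $u^{\eps,\nu}(t_k)$. Reducing the noise therefore does not extend the time during which the flow is predictable. The steady solution $u_0$ is selected with probability zero. The objects $t_k$, $u_k^\theta$ and the law of $\Theta$ do not depend on the noise, on the ratio $\nu/\eps$ or on the subsequence. By \eqref{mainest}, any two limits can be coupled so that on $[0,t_k]$ they differ by at most $2\sqrt{(\log k)/k}$ times the standard deviation at time $t_k$.
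\end{remark}

\begin{remark}
The integrability of the vorticity is optimal in the Lebesgue scale. If it is also bounded, Lemma \ref{apriori} and Yudovich's theorem \cite{Yud} show that the limit is deterministic. Some lower bound on $\eps$ in terms of $\nu$ is needed too, since the limit at fixed $\nu$ is deterministic. The range {\rm(H1)} contains the whole large-eddy regime $\nu\le\eps^2$, in which the eddy viscosity dominates.
\end{remark}

The proof has the following steps.
\begin{itemize}
\item We build vortices with one dominant pair of unstable eigenvalues. Their break-up is described by a complex number $c$, which we call the seed. It encodes a time and an orientation.
\item We show that the seed $c_k$ of the $k$-th vortex is a Gaussian variable plus an integral of the Reynolds stress of the smaller vortices. Only the energy of the latter needs to be controlled at late times.
\item We follow each vortex beyond its break-up and deduce a formula for $c_k$ in terms of $c_{k+1}$.
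\item At a level $n(\eps)\to\infty$ the Gaussian term dominates and has an almost uniform phase. The formula carries this phase to every fixed level.
\end{itemize}

\section{Proof of the main result: one step of the cascade}

\subsection{Energy estimates}\label{sec:energy}

Let $\cN=X+\mathsf M$, where $X=\sigma\cdot\nabla$, $\dv\sigma=0$, and $\mathsf M$ is a matrix field. For $w=\curl v$ we have
\[
\curl(\cN v)=Xw+\mathsf Kv,\qquad\curl(\cN^2v)=X^2w+2X\mathsf Kv+\mathsf K'v,
\]
where $\mathsf K$ and $\mathsf K'=[\mathsf K,X]+\mathsf{KM}$ are first-order operators. Let $j$ be a $C^2$ function, $G$ a vector field and $\mathsf r=\mathsf Kv+\curl G$. Then
\begin{multline}\label{ito1}
j'(w)\curl(\cN^2v)+j''(w)\big(\curl(\cN v+G)\big)^2\\
=X^2j(w)+2X\big(j'(w)\mathsf r\big)+j'(w)(\mathsf K'v-2X\curl G)+j''(w)\mathsf r^2 .
\end{multline}
Similarly,
\begin{equation}\label{ito2}
\langle\cN^2v,v\rangle+\|\cN v+G\|^2=\langle\cN v,(\mathsf M+\mathsf M^T)v\rangle+2\langle v,\cN^TG\rangle+\|G\|^2,
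\end{equation}
and the derivative in the first term on the right can be moved onto $\mathsf M$. So the It\^o terms lose no derivative in the energy and vorticity estimates, even with a smooth weight.

\begin{lemma}\label{apriori}
Let $p\ge2$, $u_0\in H^1$, $\curl u_0\in L^p$ and $\delta>0$. With probability tending to one as $\eps\to0$,
\[
\sup_{t\le1}\|u^{\eps,\nu}\|\le\|u_0\|+\delta,\qquad\sup_{t\le1}\|\curl u^{\eps,\nu}\|_{L^p}\le\|\curl u_0\|_{L^p}+\delta .
\]
\end{lemma}

\begin{proof}
Apply It\^o's formula to $\|u\|^2$ and to $\int j(\curl u)$ with $j=|\cdot|^p$, truncating $j''$ first. Let $Y=1+\|u\|^p+\|\curl u\|_{L^p}^p$. The nonlinearity does not contribute and the viscous term is non-positive. By \eqref{ito1}, \eqref{ito2} and the Calder\'on-Zygmund inequality, both drifts are at most $C\eps^2Y$ and both martingale coefficients are at most $C\eps Y$. Stop when one of the two bounds is reached and use Doob's inequality.
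\end{proof}

\subsection{An unstable vortex}\label{sec:vortex}

We use polar coordinates $z=y_1+iy_2=re^{i\alpha}$. A \emph{vortex} is a smooth field $U=\Omega(r)y^\perp$ supported in $\{r<3\}$. An \emph{array} is a finite sum
\[
\bar U(y)=\sum_j\varpi_jR_jU_j\big((y-y^j)/R_j\big),\qquad R_j\ge1,\quad\varpi_j>0,\quad\sum_j\varpi_j\le2,
\]
where the $U_j$ are vortices and the discs $B(y^j,3R_j)$ are disjoint. It is a steady Euler flow. Let $\bar\omega=\curl\bar U$ and $Lv=-P(\bar U\cdot\nabla v+v\cdot\nabla\bar U)$. On the stream function of $\Psi=\nabla^\perp\varphi$, the transpose of $L$ acts by
\[
L^T\varphi=\bar U\cdot\nabla\varphi-\Delta^{-1}(\nabla^\perp\bar\omega\cdot\nabla\varphi).
\]
In each disc we use polar coordinates about its centre. There $\bar U\cdot\nabla=\Omega\partial_\alpha$ and $\nabla^\perp\bar\omega\cdot\nabla=\mathsf J\mathsf g^2\partial_\alpha$, with $\mathsf g=|\bar\omega'/r|^{1/2}$ and $\mathsf J=\operatorname{sign}\bar\omega'$. Let $\cX$ be the space of $L^2$ functions on $\{\mathsf g\ne0\}$ with zero angular means, and define
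\[
T\varphi=\mathsf g\,(\varphi-\text{angular mean of }\varphi),\qquad Q\mathsf f=-\Delta^{-1}\partial_\alpha(\mathsf{Jgf}),\qquad\cA=\Omega\partial_\alpha+TQ .
\]
We have $\|T\varphi\|\le C\|\nabla\varphi\|$ by Poincar\'e's inequality on circles, and $\|\nabla Q\mathsf f\|\le C\|\mathsf f\|$ because $\partial_\alpha=\dv(y^\perp\,\cdot)$. Moreover $L^T=\bar U\cdot\nabla+QT$ and $TL^T=\cA T$.

\begin{lemma}\label{lift}
For any array and any integer $m\ge0$:
\begin{enumerate}
\item[\rm(a)] If $\|e^{\tau\cA}T\varphi\|\le C_1e^{\delta\tau}\|\nabla\varphi\|$ for all $\tau\ge0$, with $\delta\ge0$, then
$\|\nabla e^{\tau L^T}\varphi\|_{H^m}\le C(1+\tau)^Ce^{\delta\tau}\|\nabla\varphi\|_{H^m}$.
\item[\rm(b)] If $\cA\mathsf f=\mu\mathsf f$ and $\re\mu>0$, then $\varphi=(\mu-\bar U\cdot\nabla)^{-1}Q\mathsf f$ satisfies $T\varphi=\mathsf f$, $L^T\varphi=\mu\varphi$ and $\|\nabla\varphi\|_{H^m}\le C\|\mathsf f\|$. It is harmonic outside the discs.
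\end{enumerate}
The constants depend only on $m$, on the set of profiles $U_j$, and on $C_1$ or a lower bound for $\re\mu$.
\end{lemma}

\begin{proof}
The flow of $\bar U$ rotates each circle rigidly. Hence $e^{\tau\bar U\cdot\nabla}$ grows at most polynomially in the norm $\|\nabla\cdot\|_{H^m}$, uniformly over arrays. Also $\|\nabla QT\varphi\|_{H^{m+1}}\le C\|\nabla\varphi\|_{H^m}$. Duhamel's formula with source $QT\varphi(\tau)$ gives (a) for $m=0$, and then for all $m$ by induction. In (b), $T\varphi=(\mu-\Omega\partial_\alpha)^{-1}TQ\mathsf f=\mathsf f$, and the same induction applies. Outside the discs $\varphi=Q\mathsf f/\mu$.
\end{proof}

We now smooth the classical two-layer vortex \cite{Flierl}; see \cite{CFMS,HQSZ1} for related constructions.

\begin{proposition}\label{vortex}
There are vortices $U$, with numbers $\mu\in\mathbb C$ such that $\frac13\le|\mu|\le1$ and $\gamma=\re\mu>0$ is arbitrarily small, having the following properties.
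\begin{enumerate}
\item[\rm(a)] For an equivalent Hilbert norm on $\cX$, $\cA$ is the orthogonal sum of $\operatorname{diag}(\mu,\bar\mu)$ and of an operator with numerical range in $\{\re\le\gamma/30\}$.
\item[\rm(b)] The eigenfunction of $L^T$ for $\mu$ is $\Phi=\nabla^\perp\varphi_*$ with $\varphi_*=\phi(r)e^{-2i\alpha}$. The integrals
\[
I_0=\int\bar\omega'\phi^2\dif r,\qquad I_1=\int r^2\bar\omega'\phi\,\dif r,\qquad I_2=\int r^2\Omega'\phi\,\dif r
\]
satisfy $I_0\ne0$, $I_1\ne0$ and $I_1+I_2\ne0$.
\item[\rm(c)] For $r\ge3$, $\varphi_*=bz^{-2}$ with $b\ne0$. The field $\eta$ with vorticity $-(2\pi I_0r)^{-1}\bar\omega'\phi\,e^{2i\alpha}$ satisfies $L\eta=\mu\eta$, $\langle\eta,\Phi\rangle=1$ and $\langle\bar\eta,\Phi\rangle=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $R\in[\sqrt3,2)$. Let $\chi_0$ be the Heaviside function smoothed by an even non-negative mollifier of small width, and set
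\[
\bar\omega(r)=R^2\chi_0(1-r^2)-\chi_0(R^2-r^2).
\]
It has zero integral, so it is the vorticity of a vortex. As the width tends to zero, $\Omega$ tends to $(R^2-1)/2$ for $r\le1$ and to $(R^2/r^2-1)/2$ for $1\le r\le R$. Write $\mathsf g=\mathsf g_1+\mathsf g_2$, with supports near $r=1$ and $r=R$. Their norms in $L^2(r\dif r)$ are $R$ and $1$, and $\mathsf J$ equals $-1$ and $+1$ there. On the mode $e^{-im\alpha}$, $m\ge1$,
\[
\cA\mathsf f=-i\Big[m\Omega\,\mathsf f+\frac{\mathsf g}2\int\mathsf G_m(r,r')\,(\mathsf{Jgf})(r')\,r'\dif r'\Big],\qquad\mathsf G_m(r,r')=\Big(\frac{\min(r,r')}{\max(r,r')}\Big)^m .
\]
The other modes follow by conjugation.

Only the coupling between the two annuli fails to be skew-adjoint, and its norm is at most $C(2/3)^m$. This handles all large $m$, uniformly in the width. For each of the remaining $m$, replace $\Omega$ and $\mathsf G_m$ by their limiting values on the two circles. The error tends to zero in operator norm with the width. The resulting operator is skew-adjoint on $\{\mathsf g_1,\mathsf g_2\}^\perp$, and in the basis $(\mathsf g_1/R,\mathsf g_2)$ it is
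\[
-\frac i2\begin{pmatrix}m(R^2-1)-R^2&R^{1-m}\\-R^{1-m}&1\end{pmatrix}.
\]
With $p_m=(m-1)(R^2-1)$, its eigenvalues are
\[
-\frac i4\Big(p_m\pm\sqrt{(p_m-2)^2-4R^{2-2m}}\Big).
\]
They are imaginary for $m=1$ and $m\ge3$. For these $m$, a suitable scalar product on $\mathbb C^2$ puts the numerical range as close to the imaginary axis as we wish. For $m=2$ the imaginary part is $-(R^2-1)/4$ and the real parts are $\pm\frac14(4R^{-2}-(R^2-3)^2)^{1/2}$. These are non-zero and tend to $0$ as $R\to2$. Lemma \ref{pert} now gives (a) for small width.

Write $\mu=-2i\Omega_*$ and $\psi=(\Omega-\Omega_*)\phi$. The equation $L^T\varphi_*=\mu\varphi_*$ reads
\begin{equation}\label{psi}
\psi(r)=-\frac14\int\mathsf G_2(r,r')\bar\omega'(r')\phi(r')\dif r',\quad\text{that is,}\quad\Delta(\psi e^{\pm2i\alpha})=\frac{\bar\omega'\phi}re^{\pm2i\alpha}.
\end{equation}
This shows that (b) implies (c), with $b=I_1/(4\Omega_*)$. It also shows that $\phi$, suitably normalized, converges uniformly as the width tends to zero. So it suffices to check (b) in the limit.

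There the second row of the matrix gives $\phi(R)=\phi(1)/(1-4\Omega_*)$. Since $\Omega_*\notin\R$,
\[
I_0=\phi(R)^2-R^2\phi(1)^2\ne0,\qquad I_1=R^2(\phi(R)-\phi(1))\ne0 .
\]
Normalize by $\phi(1)=4/3$. For $R=\sqrt3$ we find $\Omega_*=(1+i/\sqrt3)/4$, $\phi(R)=4i/\sqrt3$ and $|I_1|=8$. On $[1,\sqrt3]$, \eqref{psi} gives $r^2\psi=1-ir^4/(3\sqrt3)$, whose modulus is at most $2$. Hence
\[
|I_2|\le2\int_0^1\frac{\dif\Omega}{|\Omega-\Omega_*|}=2\big(\operatorname{arsinh}\sqrt3+\operatorname{arsinh}3\sqrt3\big)<7.4 .
\]
So $I_1+I_2\neq0$ at $R=\sqrt3$. Being analytic in $R$, it is non-zero for values of $R$ arbitrarily close to $2$.
\end{proof}

\begin{lemma}\label{orbit}
For such a vortex there is a smooth Euler solution $U^0=U+V$, defined for $\tau\in\R$ and invariant under rotation by $\pi$, such that, with $\tau_+=\max(\tau,0)$,
\begin{gather}
\|V(\tau)-2\re(e^{\mu\tau}\eta)\|_{H^m}\le C_me^{2\gamma\tau}\qquad(\tau\le0),\label{orb1}\\
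\|\nabla U^0(\tau)\|_{L^\infty}\le Ce^{C\tau_+},\qquad\|U^0(\tau)\|_{H^4}\le\exp(Ce^{C\tau_+}),\label{orb2}\\
|\nabla^mV|\le C_m(1+\tau_+)\min(1,e^{\gamma\tau})|y|^{-2-m}\qquad\text{for }|y|\ge C(1+\tau_+).\label{orb3}
\end{gather}
Let $q(\tau)=\int(U^0_1+iU^0_2)^2\dif y$. Then $|q(\tau)|\le C\min(1,e^{\gamma\tau})$, and $\hat q(p)=\int_\R e^{-p\tau}q(\tau)\dif\tau$ is holomorphic and not identically zero on $\{0<\re p<\gamma\}$.
\end{lemma}

\begin{proof}
We use Grenier's method \cite{Grenier}. Lemma \ref{lift} and duality give $\|e^{\tau L}\|\le C(1+\tau)^Ce^{\gamma\tau}$ on $L^2$. The equation $\partial_\tau w+U\cdot\nabla w=-v\cdot\nabla\bar\omega$ extends this bound to every $H^m$ by induction. So $p-L$ is invertible on $H^m$ for $\re p\ge2\gamma$. We can thus determine recursively an approximate solution
\[
U+\sum_{1\le j+l\le J}e^{(j\mu+l\bar\mu)\tau}V_{jl},\qquad V_{10}=\eta,\quad V_{01}=\bar\eta,
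\]
with residual $O(e^{(J+1)\gamma\tau})$ in every $H^m$. Take the exact solution that coincides with it at a very negative time. If $m\ge4$ and $J$ is large, the $H^m$ energy estimate bounds their difference by $Ce^{(J+1)\gamma\tau}$ up to a fixed time. Letting the initial time tend to $-\infty$ gives $U^0$ and \eqref{orb1}. The $L^2$ energy estimate shows that $U^0$ does not depend on $m$ or on large $J$. The symmetry is preserved at each step.

Global existence and \eqref{orb2} are the classical two-dimensional bounds \cite[Chapter 3]{MB}. The vorticity is transported, the velocity is bounded and $\int_{-\infty}^0\|V\|_{L^\infty}<\infty$. Hence the vorticity is supported in a disc of radius $C(1+\tau_+)$. It has zero mean since $U^0\in L^2$, and \eqref{orb3} follows.

The bound on $q$ follows from \eqref{orb1}, from $\int(U_1+iU_2)^2=0$ and from conservation of energy. Finally $\frac{\dif}{\dif\tau}\int z^2\curl U^0=2iq$, while
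\[
\int z^2\curl U^0=-\overline{I_1/I_0}\;e^{\bar\mu\tau}+O(e^{2\gamma\tau})
\]
is not constant. So $q\not\equiv0$, and $\hat q\not\equiv0$ by injectivity of the Fourier transform.
\end{proof}

For $\theta\in\T$ let $U^\theta$ be $U^0$ rotated by the angle $-\theta/2$. For $c\in\mathbb C\setminus\{0\}$ define $\theta(c)\in\T$, $\tau(c)\in\R$ and $U[c]$ by
\begin{equation}\label{seed}
c=e^{i\theta(c)-\mu\tau(c)},\qquad U[c](\tau)=U^{\theta(c)}(\tau-\tau(c)),
\end{equation}
and set $U[0]=U$. Then $U[c]=U+2\re(ce^{\mu\tau}\eta)+O(|c|^2e^{2\gamma\tau})$ for $\tau\le\tau(c)$, and
\begin{equation}\label{quad}
\int\big(U[c]_1+iU[c]_2\big)^2\dif y=e^{-i\theta(c)}q(\tau-\tau(c)).
\end{equation}

\subsection{The initial datum and the rescaled equation}\label{sec:datum}

Fix vortices $U^{[N]}$, $N\ge1$, as in Proposition \ref{vortex}, with $\gamma^{[N]}$ decreasing to $0$. By Lemma \ref{orbit} we can choose ratios
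\[
\Lambda^{[N]}\ge10^5\gamma^{[N]}/\gamma^{[N+1]}\qquad\text{with}\qquad\hat q^{[N']}\big(\mu^{[N]}/\Lambda^{[N]}\big)\ne0\quad\text{for }N'=N,N+1 .
\]
Let $N(k)$, $k\ge k_0$, start at $1$ and tend to infinity by steps of $0$ or $1$. We write $U_k,\mu_k,\gamma_k,\Lambda_k,b_k,q_k$ for the objects with index $N(k)$. Set
\begin{gather*}
\ell_k=\exp(-100^k),\qquad x_k=(1/k,0),\qquad\lambda_{k_0}=10^{5k_0},\qquad\lambda_{k+1}=\Lambda_k\lambda_k,\\
u_k(x)=\lambda_k\ell_k\,U_k\Big(\frac{x-x_k}{\ell_k}\Big),\qquad u_0=\sum_{k\ge k_0}u_k .
\end{gather*}
We let $\gamma_k\to0$ so that the unstable mode turns many times while it grows. This is what makes the angle uniform for anisotropic noises.

\medskip\noindent\textbf{Constants.}
At level $k$, the positive constants $C$ and $c_0$ depend only on the value $N(k)$. They do not otherwise depend on $k$, $k_0$, the map $N(\cdot)$, $\eps$, $\nu$ or the noise. All estimates are claimed for $k\ge k_*(N(k))$, where $k_*$ is a function that we enlarge finitely many times. Once $k_*$ is fixed, we take $k_0\ge k_*(1)$ and let $N(\cdot)$ grow so slowly that $k\ge k_*(N(k))$ for all $k\ge k_0$. In particular, we may assume $C\le k^{1/10}$ for each constant that appears.

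The first requirement is $k_*(N)\ge\Lambda^{[N]}+\|U^{[N]}\|_{C^{12}}$. It gives $10^{5k}\le\lambda_k\le k^k$. So $u_0$ has the properties stated in Theorem \ref{main}, and $\|u_0\|_{H^1}+\|\curl u_0\|_{L^4}\le1$. We write
\[
A\prec A'\qquad\text{if}\qquad|A|\le e^{Ck^2}A' .
\]
Powers of $\lambda_k$ are absorbed by $\prec$, whereas $e^{Ck^2}$ is negligible against $e^{k^3}$, $e^{2^k}$ and $\ell_k^{-c_0}$.

\medskip\noindent\textbf{The frame of the $k$-th vortex.}
Fix $k$ and drop it from $U,\mu,\gamma,\lambda,\Lambda,\ell$. Put
\[
y=\frac{x-x_k}\ell,\qquad\tau=\lambda t,\qquad u^{\eps,\nu}=\lambda\ell\,\hat u,\qquad\rho=\frac{\ell_{k+1}}{\ell}=\ell^{99},\qquad\zeta=\frac\eps{\ell^2}.
\]
All times below satisfy $\tau\le C\,100^k\le\lambda$, so time integration is harmless for $\prec$. The field $\sum_{j\le k}u_j$ becomes an array $\bar U=U+B$, with $\varpi_j=\lambda_j/\lambda$ and $R_j=\ell_j/\ell$. The part $B$ is supported in $\{|y|\ge1/(2k^2\ell)\}$, satisfies $|B|\le C|y|$, and has bounded derivatives. From now on $L$ is the linearization at $\bar U$.

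Let $\cI$ be the image of the disc $\{|x|<1/(k+\frac14)\}$. It contains all the smaller vortices, and its distance to the discs of the array is at least $1/(5k^2\ell)$.

\begin{lemma}\label{dich}
The operator $L^T$ has an eigenpair $(\tilde\mu,\tilde\Phi)$ such that $\|\tilde\Phi\|_{H^6}\le C$, $\tilde\Phi$ is curl free outside the discs of the array, and
\begin{equation}\label{close}
|\tilde\mu-\mu|+\|\tilde\Phi-\Phi\|\le100^{-k}\ell^2 .
\end{equation}
On $\cI$,
\begin{equation}\label{inner}
|\nabla\tilde\Phi|+|\nabla^2\tilde\Phi|\le Ck^8\ell^4,\qquad|\nabla(\tilde\Phi-\Phi)|\le C\,100^{-k}k^4\ell^4 .
\end{equation}
There is a projection $\Pi$ commuting with $e^{\tau L}$ such that, for real $v$ and $\tau\ge0$,
\begin{equation}\label{split}
\|\Pi v\|_{H^{-3}}\le C|\langle v,\tilde\Phi\rangle|,\qquad\|e^{\tau L}(I-\Pi)v\|_{H^{-3}}\le Ce^{\gamma\tau/10}\|v\|_{H^{-3}} .
\end{equation}
\end{lemma}

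\begin{proof}
We have $\cA=\bigoplus_{j\le k}\varpi_j\cA_j+\cR$, where $\cA_j$ is unitarily equivalent to the operator of $U_j$ and $\cR$ couples different discs. Since $\varpi_j\gamma_j\le10^{-5}\gamma$ for $j<k$, the direct sum satisfies Proposition \ref{vortex}(a). The discs $i\ne j$ are at distance at least $1/(2ij\ell)$, and $Q\mathsf f$ is the potential of a density of dipoles. Therefore
\[
\|\cR_{ij}\|\le C(\varpi_i\varpi_j)^{1/2}R_iR_j(ij\ell)^2,\qquad\|\cR\|\le C\lambda^{-1}\Big(\sum_j\lambda_j^{1/2}\ell_jj^2\Big)^2\le C\lambda^{-1}.
\]
Let $\mathsf f_*$ be the eigenvector of $\cA_k$ associated with $\varphi_*$. As $|\nabla\varphi_*|\le C|y|^{-3}$, we have the better bound
\[
\|\cR\mathsf f_*\|+\|\nabla(B\cdot\nabla\varphi_*)\|\le C\sum_{j<k}\varpi_j^{1/2}R_j(jk\ell)^3\le Ck^3\lambda^{-1/2}\ell^2 .
\]
Lemma \ref{pert} gives an eigenpair $(\tilde\mu,\tilde{\mathsf f})$ of $\cA$, and Lemma \ref{lift}(b) gives $\tilde\Phi=\nabla^\perp\tilde\varphi$. The identity
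\[
(\tilde\mu-\bar U\cdot\nabla)(\tilde\varphi-\varphi_*)=Q(\tilde{\mathsf f}-\mathsf f_*)+(\mu-\tilde\mu)\varphi_*+B\cdot\nabla\varphi_*
\]
yields \eqref{close}. Then \eqref{inner} follows from $\varphi_*=bz^{-2}$ and interior estimates for the harmonic field $\tilde\Phi-\Phi$.

For $\Psi=\nabla^\perp\varphi$, take the spectral coordinates of $T\varphi$ along $\tilde{\mathsf f}$ and its conjugate. Let $\Pi^T\Psi$ be the combination of $\tilde\Phi$ and its conjugate with these coefficients. Then $T(I-\Pi^T)\varphi$ lies in the complementary spectral subspace, where $\|e^{\tau\cA}\|\le Ce^{\gamma\tau/20}$. Lemma \ref{lift}(a) with $m=3$ and duality give \eqref{split}.
\end{proof}

Let $v=\hat u-\bar U$ and $\hat W^i_\tau=\lambda^{1/2}W^i_{\tau/\lambda}$. Equation \eqref{SNS} becomes
\begin{equation}\label{eqv}
\dif v=\big[Lv-P\dv(v\otimes v)+P\cD v+F\big]\dif\tau+\sum_i(P\cN_iv+G_i)\,\dif\hat W^i .
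\end{equation}
Here $\cN_i$ is $\eps\lambda^{-1/2}\cL_i$ written in the variable $y$, and
\begin{gather*}
\cD=\frac{\nu}{\lambda\ell^2}\Delta+\frac12\sum_i\cN_i^2+\frac{\eps^2}\lambda M,\\
F=P\Big(\cD\bar U+\frac{\eps^2f}{\lambda^2\ell}\Big),\qquad G_i=P\cN_i\bar U+\frac{\eps g_i}{\lambda^{3/2}\ell}.
\end{gather*}
We have $\|\bar U\|\le C\ell^{-2}$, $\|\nabla\bar U\|\le C\ell^{-1}$ and $\|\nabla^2\bar U\|_{H^4}\le C$. Hence the coefficients of $\cD$ and $(\cN_i)$ are $O(\zeta)$ in $C^6_b$, and $F$ and $(G_i)$ are $O(\zeta)$ in $H^2$, with $\ell^2$ norms in $i$.

The non-viscous part of $F$ is $O(\eps\zeta)$ in $L^2$. Also $L\Delta\bar U=0$, because $\Delta\bar U$ is a sum of radial vortices in the same discs. So $\langle\Delta\bar U,\tilde\Phi\rangle=0$ and
\begin{equation}\label{FPhi}
|\langle F,\tilde\Phi\rangle|\le C\zeta^2 .
\end{equation}
Finally, $v(0)$ consists of the smaller vortices. Each has zero integral and lies in a disc where $\tilde\Phi$ is a gradient. Thus
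\begin{equation}\label{init}
\|v(0)\|_{H^1}\le C\rho,\qquad\|v(0)\|\le C\rho^2,\qquad\|v(0)\|_{H^{-3}}\le C\rho^4,\qquad\langle v(0),\tilde\Phi\rangle=0 .
\end{equation}

\begin{lemma}\label{coupling}
Let $\Gamma_{k,i}=\langle G_i,\tilde\Phi\rangle$ and $|\Gamma_k|^2=\sum_i|\Gamma_{k,i}|^2$. Then $|\Gamma_k|\le C\eps$. Under {\rm(H2)}, $|\Gamma_k|\ge\eps\lambda_k^{-2}$ for all $k$ beyond a threshold that depends only on the noise.
\end{lemma}

\begin{proof}
We compute $\Gamma_{k,i}$ in units of $\eps\lambda^{-1/2}$. Each error below is proportional to $\|\sigma_i\|_{H^{10}}+\|g_i\|_{H^{10}}$. Since $\|u_0\|_{H^1}\le1$, both $G_i$ and $\cN_iB$ have $L^2$ norm $O(\lambda^{-1}\ell^{-2})$ in these units. Replacing $\tilde\Phi$ by $\Phi$ therefore costs $O(100^{-k}\lambda^{-1})$. The $L^2$ norm of $\Phi$ on the support of $B$ is $O(k^4\ell^2)$, so $\cN_iB$ contributes $O(k^4\lambda^{-1})$.

In $\langle\cN_iU,\Phi\rangle$, expand $\sigma_i$ at $x_k$. The remainder is $O(\ell)$. The constant part and the rotation produce the angular modes $\pm1$ and $0$, which pair to zero with $\Phi$. The strain is $\nabla^\perp(\beta z^2+\bar\beta\bar z^2)$, where $|\beta|$ is a fixed multiple of its norm. For $\sigma=\nabla^\perp z^2$ a direct computation gives
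\[
\curl(\cL U)=-2ir\big(\bar\omega'+(1-\kappa)\Omega'\big)e^{2i\alpha}.
\]
So the strain contributes $4\pi i\beta(I_1+(1-\kappa)I_2)$.

For the term containing $g_i$, integrate its stream function against $-\Delta\varphi_*$. This function is compactly supported and lies in the mode $e^{-2i\alpha}$, and $\int z^2\Delta\varphi_*=-8\pi b$. The contribution is $\lambda^{-1}(8\pi b\beta'+O(\ell))$, where $\beta'$ is defined from the strain of $g_i$ at $x_k$. Since $x_k\to0$, the lemma follows from Proposition \ref{vortex} in both cases of (H2).
\end{proof}

\noindent\textbf{The good event.}
Let $n=n(\eps)$ be the largest $k$ such that
\begin{equation}\label{defn}
\eps\le\ell_k^4\,e^{-2^k}.
\end{equation}
Then $n\to\infty$ as $\eps\to0$. We work at the levels $k\le n$, and also at level $n+1$ if $\eps\le\ell_{n+1}^3$. At each level the proofs involve a fixed number of scalar martingales $\mathcal M$ and of stochastic convolutions with $e^{-\gamma\tau/10}e^{\tau L}(I-\Pi)$. They are stopped when the norm under study reaches $1$. Their integrands are then $O(\zeta)$, or $O(\zeta\ell^{-1/10})$ in Lemma \ref{gronwall}. Let $\cG$ be the event on which $\sup_t\|\curl u^{\eps,\nu}\|_{L^4}\le2$ and, at all these levels and all times,
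\begin{equation}\label{good}
|\mathcal M_\tau|\le k\big(\langle\mathcal M\rangle_\tau+\rho^{20}\big)^{1/2},\qquad\|\text{convolutions}\|_{H^{-3}}\le e^{2k^2}(\zeta+\rho^4).
\end{equation}
By Lemma \ref{mart}, the probability that \eqref{good} fails at level $k$ is at most $k^{-2}$. For fixed $k$ it tends to $0$ with $\eps$, since $\zeta\to0$. Dominated convergence and Lemma \ref{apriori} give $\mathbb P(\cG)\to1$.

\subsection{The seed of a vortex}

For $k\le n$ set
\[
s=s_k=\eps+\rho^4,\qquad e^{\gamma\tau_1}=s^{-3/4},\qquad r_k=e^{3k^3}(\zeta^2+s^{7/6}).
\]
By \eqref{defn},
\begin{equation}\label{sizes}
s\le\ell^4,\qquad\zeta^2\le\eps e^{-2^k},\qquad r_k\le\tfrac12\eps e^{-k^3}+\ell_{k+1}^{4.5}\le s .
\end{equation}
We define the seed, its Gaussian part, and the action of the smaller vortices:
\begin{gather*}
c_k=e^{-\tilde\mu\tau_1}\langle v(\tau_1),\tilde\Phi\rangle,\qquad\xi_k=\sum_i\Gamma_{k,i}\int_0^{\tau_1}e^{-\tilde\mu\tau}\dif\hat W^i_\tau,\\
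J(\tau_0)=\int_0^{\tau_0}e^{-\tilde\mu\tau}\int_\cI v\otimes v:\nabla\tilde\Phi\,\dif y\,\dif\tau .
\end{gather*}

\begin{proposition}\label{linear}
On $\cG$, for $k\le n$, we have $\sup_{\tau\le\tau_1}\|v\|_{H^1}\prec s^{1/4}$, $c_k\prec s$ and $\xi_k\prec\eps+\rho^{10}$. For every $\tau_0\in[0,\tau_1]$,
\begin{equation}\label{seedformula}
|c_k-\xi_k-J(\tau_0)|\le Ck^8\ell_{k+1}^4e^{-\gamma\tau_0}+r_k .
\end{equation}
\end{proposition}

It is essential that the first term on the right carries no factor $e^{Ck^2}$. As in \cite{BGS,Lin}, we combine a semigroup bound in a weak norm with transport of vorticity. Here the vorticity estimate must also be localized away from the smaller vortices.

\begin{proof}
Let $\chi$ be a cut-off equal to $0$ for $|x|\le1/(k+\frac34)$ and to $1$ for $|x|\ge1/(k+\frac12)$. Its derivatives in $y$ are bounded by $1$, and $\bar U\cdot\nabla\chi=0$. Let $w=\curl v$. With suprema over $[0,\tau]$, define
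\begin{gather*}
E=\sup\|v\|,\qquad\Eo=\sup\|v\|_{L^2(\cI^c)},\qquad Y=\sup\|v\|_{H^1},\qquad Z=\sup\|\chi w\|,\\
A=\zeta+\rho^4+\sup\|v\|_{H^{-3}},\qquad\Xi=(\zeta+\rho^4)e^{\gamma\tau/10}+se^{\gamma\tau}.
\end{gather*}
On $[0,\tau_1]$ we have $\Xi\le3s^{1/4}$. We argue up to the first time at which $Y=1$ or $A=e^{k^3}\Xi$. In particular $A\le\ell^{1/2}$.

\emph{Step 1: interpolation.} Mollify $v$ with a radial kernel supported in a disc of radius $\delta\le1$. By Newton's theorem, the difference with $v$ is the convolution of $w$ with a kernel supported in the same disc, of $L^1$ norm $C\delta$. So $\Eo\le C\delta Z+C\delta^{-3}A$, and likewise for $E$. Therefore
\begin{equation}\label{interp}
E\le C(Y^{3/4}A^{1/4}+A),\qquad\Eo\le C(Z^{3/4}A^{1/4}+A).
\end{equation}

\emph{Step 2: enstrophy.} The Euler terms in the equation of $w$ are $-(\bar U+v)\cdot\nabla w-v\cdot\nabla\bar\omega$. Apply It\^o's formula to $\|w\|^2$ and $\|\chi w\|^2$. By \eqref{ito1} the It\^o terms are $O(\zeta^2)$. The martingale coefficients are $O(\zeta\|w\|)$ and $O(\zeta\|\chi w\|)$. With the weight, the viscous term is at most $C\zeta Y^2\le C(\zeta^2+Y^4)$. Using \eqref{init} and \eqref{good}, we get
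\[
Y\prec\rho+E+\zeta,\qquad Z^2\prec Z\big(Y\sup\|v\|_{L^\infty}+\Eo+\zeta\big)+Y^4+\zeta^2+\rho^{10}.
\]
The first bound and \eqref{interp} give $Y\prec\rho+A$. On $\cG$ we have $\|w\|_{L^4}\le C\ell^{-1/2}$, so
\[
\|v\|_{L^\infty}\le C\|v\|_{H^1}^{0.9}\|v\|_{W^{1,4}}^{0.1}\le C\ell^{-1/20}Y^{0.9}.
\]
Hence $Z\prec\rho^{1.89}+A+\Eo$, and \eqref{interp} gives $Z\prec\rho^{1.89}+A$. Since $A\ge\rho^4$, we conclude that
\begin{equation}\label{Eout}
\Eo^2\prec A^2+\rho^{2.8}A^{1/2}\le(A+\rho^{0.8})A .
\end{equation}

\emph{Step 3: energy.} The production term $-2\int v\cdot\nabla\bar U\cdot v$ only involves $\cI^c$. By \eqref{ito2} and \eqref{good},
\[
(E^2-\|v(0)\|^2)_+\prec\Eo^2+\zeta E+\zeta^2+\rho^{10}.
\]
Young's inequality gives
\begin{equation}\label{energy}
E^2\le C\rho^4+e^{Ck^2}(A+\rho^{0.8})A .
\end{equation}

\emph{Step 4: the weak norm.} We have $s^2e^{\gamma\tau_1}=s^{5/4}$, $\rho\le s^{1/4}$ and $\rho^{0.8}\zeta\le\rho^{0.7}\eps$. So
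\begin{equation}\label{errors}
\int_0^\tau e^{-\gamma\tau'}(A+\rho^{0.8})A\,\dif\tau'\prec e^{2k^3}\big(\zeta^2+s^{5/4}+\rho^{0.7}s\big)\prec e^{-k^3}r_k .
\end{equation}
By \eqref{eqv}, the quantity $\mathsf a=\langle v,\tilde\Phi\rangle$ satisfies $\mathsf a(0)=0$ and
\[
\dif\mathsf a=\Big[\tilde\mu\mathsf a+\int v\otimes v:\nabla\tilde\Phi+\langle\cD v+F,\tilde\Phi\rangle\Big]\dif\tau+\sum_i\big(\Gamma_{k,i}+\langle\cN_iv,\tilde\Phi\rangle\big)\dif\hat W^i .
\]
By \eqref{FPhi} and the smoothness of $\tilde\Phi$, the terms containing $\cD$, $F$ and $\cN_i$ have coefficients $O(\zeta A)$. The integral over $\cI^c$ is $O(\Eo^2)$. By \eqref{good}, \eqref{Eout} and \eqref{errors}, all of these contribute $\prec e^{-k^3}r_k$ to $e^{-\tilde\mu\tau}\mathsf a$. The Gaussian term contributes $\prec\eps+\rho^{10}$. By \eqref{inner}, \eqref{energy} and \eqref{errors},
\[
|J(\tau)-J(\tau_0)|\le Ck^8\ell^4\rho^4e^{-\gamma\tau_0}+r_k/2\qquad(\tau_0\le\tau).
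\]
In particular $\mathsf a\prec se^{\gamma\tau}$.

For $(I-\Pi)v$ we use Duhamel's formula and $\|P\dv(v\otimes v)\|_{H^{-3}}\le CE^2$. Then \eqref{split}, \eqref{init}, \eqref{good}, \eqref{energy} and \eqref{errors} give $\|(I-\Pi)v\|_{H^{-3}}\prec\Xi$. Thus $A\prec\Xi$ and $Y\prec s^{1/4}$. The stopping time is therefore not reached before $\tau_1$, and all the claims follow.
\end{proof}

\subsection{The break-up of a vortex}

Given $c$, let $V=U[c]-U$, $d=v-V$ and $h(\tau)=|c|e^{\gamma\tau}$. Then
\begin{equation}\label{eqd}
\dif d=\big[Ld-P\dv(V\otimes d+d\otimes V+d\otimes d)-S+P\cD d+F'\big]\dif\tau+\sum_i(P\cN_id+G_i')\dif\hat W^i,
\end{equation}
with $S=P\dv(B\otimes V+V\otimes B)$, $F'=F+P\cD V$ and $G_i'=G_i+P\cN_iV$. By \eqref{orb3}, $\|S\|_{H^1}\prec\ell\min(1,h)$ for $\tau\le\tau(c)+\sqrt k$. We use \eqref{eqd} with $c=0$, or with $c=c_k$ after time $\tau_1$. All processes are then adapted.

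\begin{lemma}\label{gronwall}
Assume $\eps\le\ell^3$. On $\cG$, for $\tau'\le\tau\le\tau(c)+\sqrt k$ (with $\tau(0)=\infty$), and as long as $\|d\|\le1$,
\[
\|d(\tau)\|^2\le\big(\|d(\tau')\|^2+\ell^{1/2}\big)\exp\Big(2\int_{\tau'}^\tau\|\nabla(B+U[c])\|_{L^\infty}\Big).
\]
In particular, taking $c=0$, we have $\|v(\tau)\|\le\ell^{1/8}$ for $\tau\le c_0\log(1/\ell)$.
\end{lemma}

\begin{proof}
We have $\zeta\le\ell$, and $\|V\|_{H^4}\le\ell^{-1/10}$ by \eqref{orb2}. In It\^o's formula for $\|d\|^2$, the viscous term is non-positive. By \eqref{ito2} and \eqref{good}, all other terms except $-2\int d\cdot\nabla(B+U[c])\cdot d$ add up to $\prec\ell^{0.9}$. Apply Gronwall's lemma.
\end{proof}

\begin{proposition}\label{breakup}
On $\cG$, if $k\le n$ and $|c_k|\ge s_k^{1.02}$, then
\[
\|\hat u(\tau)-B-U[c_k](\tau)\|\le\ell^{1/8}\qquad\text{for }0\le\tau\le\tau(c_k)+\sqrt k .
\]
\end{proposition}

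\begin{proof}
Take $c=c_k$. Then $s^{0.27}\le h(\tau_1)\prec s^{1/4}$. By Proposition \ref{linear}, $\|d\|_{H^1}\prec s^{1/4}\le\ell$ on $[0,\tau_1]$. The definition of $c_k$, with \eqref{orb1} and \eqref{close}, gives the cancellation
\[
\langle d(\tau_1),\tilde\Phi\rangle\prec\ell\,h(\tau_1).
\]
Define $\tau_2$ by $h(\tau_2)=\ell^{c_0}$, with $c_0<1/4$ chosen below. Let $Y$ and $A$ now be the suprema of $\|d\|_{H^1}$ and $\|d\|_{H^{-3}}$ over $[\tau_1,\tau]$. We claim that
\begin{equation}\label{boot}
Y\le s^{1/5}+\ell^{1/4}h\qquad\text{on }[\tau_1,\tau_2],
\end{equation}
and we argue up to the first time of equality.

The source in the equation of $\curl d$ is $-d\cdot\nabla\curl(B+U[c])$, whose norm is at most $C\|d\|$. The unweighted enstrophy estimate and \eqref{interp} give $Y\prec s^{1/4}+\ell h+A$. Next, $s^{1/5}\le\ell^{1/2}$ and $\zeta+\rho^4\le s^{2/5}\le\ell^{1/2}h(\tau_1)$. So the drift in \eqref{eqd}, apart from $Ld$, has $H^{-3}$ norm
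\[
\prec(h+Y)Y+\ell h+\zeta\prec(\ell^{1/2}+\ell^{1/4}h)h .
\]
Duhamel's formula from $\tau_1$, together with \eqref{split}, \eqref{good} and the cancellation, gives
\[
A\prec s^{1/4}e^{\gamma(\tau-\tau_1)/10}+(\ell^{1/2}+\ell^{1/4}h)h .
\]
Since $e^{\gamma(\tau-\tau_1)}\le s^{-0.27}$, we obtain $Y\prec s^{0.22}+\ell^{1/4+c_0}h$. This strictly improves \eqref{boot} and proves the claim.

Thus $\|d\|\le2\ell^{1/4}$ up to time $\tau_2$. We have $\tau(c_k)-\tau_2=c_0\gamma^{-1}\log(1/\ell)$. By Lemma \ref{gronwall} and \eqref{orb2}, on the remaining interval
\[
\|d\|^2\le5\,\ell^{1/2-Cc_0}\exp(Ce^{C\sqrt k}),
\]
with $C$ independent of $c_0$. This is at most $\ell^{1/4}$ if $Cc_0\le1/8$.
\end{proof}

\subsection{Transmission of the seed}

Let
\[
m_k=-6i\,b_k\Lambda_k\,(k(k+1))^4\,\ell_{k+1}^4\,\hat q_{k+1}(\mu_k/\Lambda_k),\qquad D_k(c)=m_k\,e^{-i\theta(c)-\mu_k\tau(c)/\Lambda_k},
\]
where $\theta(c)$ and $\tau(c)$ are given by \eqref{seed} for the vortex $U_{k+1}$. By the choice of $\Lambda_k$, the ratio $|m_k|/(k^8\ell_{k+1}^4)$ lies between $c_0$ and $C$.

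\begin{proposition}\label{transfer}
The following hold on $\cG$.
\begin{enumerate}
\item[\rm(a)] If $k<n$ and $|c_{k+1}|\ge s_{k+1}^{1.02}$, then $|D_k(c_{k+1})|\ge\ell_{k+1}^{4.01}$ and
\[
|c_k-\xi_k-D_k(c_{k+1})|\le k^{-2}|D_k(c_{k+1})|+\eps e^{-k^3}.
\]
\item[\rm(b)] $|c_n-\xi_n|\le\eps e^{-n^3}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Write $c=c_{k+1}$, $D=D_k(c)$ and $\tau_0=(\tau(c)+\sqrt k)/\Lambda$. Since $\gamma_k/\Lambda\le10^{-5}\gamma_{k+1}$,
\[
e^{-\gamma\tau(c)/\Lambda}\ge|c|^{10^{-5}}.
\]
As $s_{k+1}\ge\ell_{k+1}^{396}$, this gives $|D|\ge\ell_{k+1}^{4.01}$. As $s_{k+1}\ge(s_k/2)^{100}$, it also gives $\tau_0\le\tau_1$.

In frame $k$, the next vortex is centred at the real point $y_*=-1/(k(k+1)\ell)$. Proposition \ref{breakup} at level $k+1$ says that, for $\tau\le\tau_0$,
\begin{equation}\label{vform}
v(\tau,y)=\Lambda\rho\,\big(U_{k+1}[c]+d\big)\Big(\Lambda\tau,\frac{y-y_*}\rho\Big),\qquad\|d\|\le\ell_{k+1}^{1/8}.
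\end{equation}
The energy of $U_{k+1}[c]$ is constant. By \eqref{orb3}, the part of it outside the disc of radius $\rho^{-1/2}$ is $\prec\rho$. So \eqref{inner} allows us to freeze $\nabla\tilde\Phi$ at $y_*$:
\begin{equation}\label{freeze}
\int_\cI v\otimes v:\nabla\tilde\Phi-\Lambda^2\rho^4\,\nabla\tilde\Phi(y_*):\int U_{k+1}[c]\otimes U_{k+1}[c]\ \prec\ \ell_{k+1}^{4+1/8}.
\end{equation}
Only the trace-free part of the last integral matters, and it is bounded by $C\min(1,e^{\gamma_{k+1}(\Lambda\tau-\tau(c))})$. By \eqref{close} and \eqref{inner}, replacing $(\tilde\mu,\tilde\Phi)$ by $(\mu,\Phi)$ in this main term changes $J(\tau_0)$ by at most $C\,100^{-k}|D|$.

Near $y_*$ the function $\varphi_*=b_kz^{-2}$ is holomorphic. So, for any vector $p$,
\[
p\otimes p:\nabla\Phi(y_*)=-i\varphi_*''(y_*)(p_1+ip_2)^2=-6ib_k(k(k+1)\ell)^4(p_1+ip_2)^2 .
\]
By \eqref{quad}, the main term of $J(\tau_0)$ is therefore
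\[
\frac{D}{\hat q_{k+1}(\mu/\Lambda)}\int_{-\tau(c)}^{\sqrt k}e^{-\mu\tau/\Lambda}q_{k+1}(\tau)\,\dif\tau=D\,\big(1+O(e^{-\gamma\sqrt k/\Lambda}+|c|^{1/2})\big).
\]
Finally we apply \eqref{seedformula}. Its first error term is at most $Ce^{-\gamma\sqrt k/\Lambda}|D|$. The errors $\ell_{k+1}^{4+1/8}$ and $\ell_{k+1}^{4.5}$ from \eqref{freeze} and \eqref{sizes} are negligible against $k^{-2}|D|$. This proves (a).

(b) Take $k=n$. By the definition of $n$, we have $\ell_{n+1}^4<\eps e^{2^{n+1}}$. If $\eps\ge\ell_{n+1}^3$, use \eqref{seedformula} with $\tau_0=0$, and \eqref{sizes}. Otherwise Lemma \ref{gronwall} applies at level $n+1$. It gives \eqref{vform} with $c=0$ up to the time $\tau_0=\min(\tau_1,c_0\Lambda^{-1}\log(1/\ell_{n+1}))$. The main term in \eqref{freeze} then vanishes, because the vortex is radial. So \eqref{seedformula} gives $|c_n-\xi_n|\le\ell_{n+1}^{4+c_0}+r_n$ for a smaller $c_0$. This is at most $\eps e^{-n^3}$.
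\end{proof}

\section{The limit $\eps\to0$}

\subsection{Creation of the random angle}

The pair $(\xi_{n-1},\xi_n)$ is a centred Gaussian vector in $\mathbb C^2$. Let $\Sigma_k^2=\E|\xi_k|^2$. For $k=n-1,n$, It\^o's isometry gives
\[
\Sigma_k^2=(1+o(1))\frac{|\Gamma_k|^2}{2\gamma_k},\qquad|\E\xi_k^2|\le4|\Gamma_k|^2 .
\]
Written in the time $t$, the two integrands have exponents whose moduli are comparable to $\lambda_{n-1}$ and to $\lambda_n\ge10^5\lambda_{n-1}$. Hence
\[
|\E\xi_{n-1}\xi_n|+|\E\xi_{n-1}\bar\xi_n|\le|\Gamma_{n-1}||\Gamma_n| .
\]
Since $\gamma_k\to0$, the covariance of $(\xi_{n-1}/\Sigma_{n-1},\xi_n/\Sigma_n)$ tends to that of two independent standard circular Gaussian variables. The limit is non-degenerate, so the laws converge in total variation. Up to an error $o(1)$ in all probabilities, we may thus compute as if $\xi_{n-1}$ and $\xi_n$ were independent and circular. By Lemma \ref{coupling}, $\Sigma_k\ge\frac12\eps\lambda_k^{-2}$.

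Set
\[
D=D_{n-1}(\xi_n),\qquad\tilde c=\xi_{n-1}+D .
\]
Multiplying $c$ by $e^{i\alpha}$ leaves $\tau(c)$ unchanged and adds $\alpha$ to $\theta(c)$. So $D$ is rotation invariant in law, and so is the independent sum $\tilde c$. Consequently the phase $\theta(\tilde c)$, taken for the vortex $U_{n-1}$, is uniform on $\T$.

Moreover, with probability tending to one,
\begin{equation}\label{lower}
|\xi_n|\ge n^{-1/2}\Sigma_n,\qquad|\tilde c|\ge n^{-1/2}(\Sigma_{n-1}+|D|).
\end{equation}
For the second bound, condition on $D$. If $|D|\ge n^{1/4}\Sigma_{n-1}$, failure forces $|\xi_{n-1}|\ge\frac12n^{1/4}\Sigma_{n-1}$. Otherwise it forces $\xi_{n-1}$ into a given disc of radius $2n^{-1/4}\Sigma_{n-1}$. Both events have probability $o(1)$.

\subsection{Propagation to the large scales}

We work on the intersection of $\cG$ with the event \eqref{lower}. Since $s_k=\eps+\ell_{k+1}^{3.96}$ and $\eps\le\ell_k^4$,
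\begin{equation}\label{criterion}
|c_k|\ge e^{-3k^2}(\eps+\ell_{k+1}^{4.01})\quad\Longrightarrow\quad|c_k|\ge s_k^{1.02}.
\end{equation}
Proposition \ref{transfer}(b) gives $|c_n/\xi_n-1|\le n^{-2}$. As $\eps\ge\ell_{n+1}^{4.01}$, criterion \eqref{criterion} applies at level $n$. Proposition \ref{transfer}(a) and \eqref{lower} then give
\[
|c_{n-1}/\tilde c-1|\le Cn^{-3/2},
\]
and \eqref{criterion} applies at level $n-1$.

For $k\le n-2$ we have $\eps\le\ell_{k+1}^{400}$, so $\xi_k\prec\eps+\rho^{10}$ is negligible against $\ell_{k+1}^{4.01}$. By downward induction, \eqref{criterion} applies at every level, and
\begin{equation}\label{recursion}
\Big|\frac{c_k}{D_k(c_{k+1})}-1\Big|\le2k^{-2},\qquad k_0\le k\le n-2 .
\end{equation}

Write
\[
c_k=e^{i\theta_k-\mu_k\lambda_kT_k},\qquad m_k=e^{i\beta_k-\mu_k\lambda_k\delta_k}.
\]
The numbers $\beta_k$ and $\delta_k$ depend only on $u_0$. Both $\delta_k$ and $T_k$ lie in $(0,C\,100^k/\lambda_k]$. Taking logarithms in \eqref{recursion},
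\begin{equation}\label{steps}
|\theta_k+\theta_{k+1}-\beta_k|+\lambda_k|T_k-T_{k+1}-\delta_k|\le Ck^{-2}\le k^{-7/4}.
\end{equation}

We can now define the remaining objects of Theorem \ref{main}. Let
\[
t_k=\sum_{j\ge k}\delta_j<1,\qquad\bar\theta_{k_0}=0,\qquad\bar\theta_{k+1}=\beta_k-\bar\theta_k,
\]
\[
u_k^\theta(t,x)=\lambda_k\ell_k\,U_k^{\bar\theta_k+(-1)^k\theta}\Big(\lambda_k(t-t_k),\frac{x-x_k}{\ell_k}\Big).
\]
None of them depends on the noise. Set also
\[
\Theta^\eps=(-1)^{n-1}(\theta_{n-1}-\bar\theta_{n-1})
\]
on our event, and $\Theta^\eps=0$ elsewhere. Since $\theta_{n-1}-\theta(\tilde c)\to0$ in probability, $\Theta^\eps$ converges in law to the uniform distribution on $\T$.

Fix $k$ and sum \eqref{steps} from $k$ to $n-2$. As $T_{n-1}$ and $t_{n-1}$ tend to $0$, we get for small $\eps$
\[
|\theta_k-\bar\theta_k-(-1)^k\Theta^\eps|+\lambda_k|T_k-t_k|\le3k^{-3/4}.
\]
By \eqref{orb1}--\eqref{orb3}, the map $(\theta,\tau)\mapsto U_k^\theta(\tau)$ is Lipschitz from $\T\times(-\infty,1]$ to $L^2$. Proposition \ref{breakup} therefore shows that, with probability tending to one,
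\begin{equation}\label{prelimit}
\sup_{t\le t_k}\Big\|u^{\eps,\nu}(t)-\sum_{j<k}u_j-u_k^{\Theta^\eps}(t)\Big\|\le\lambda_k\ell_k^2\big(\ell_k^{1/8}+Ck^{-3/4}\big)\le\frac{\|u_k\|}{\sqrt k}.
\end{equation}

\subsection{Passage to the limit}

Stop $u^{\eps,\nu}$ when its $H^1$ norm reaches $2$. By Lemma \ref{apriori} this changes it with probability $o(1)$. The stopped process has drift bounded in $H^{-1}$ and noise coefficients bounded in $L^2$. Kolmogorov's criterion and the Arzel\`a-Ascoli theorem give tightness in $C([0,1];L^2_{\rm loc})$. Tested against a smooth, compactly supported, divergence-free field, the right-hand side of \eqref{SNS} tends to zero in probability. The nonlinear term is continuous in this topology. Together with Lemma \ref{apriori} and lower semicontinuity of the norms, this proves (i).

Suppose $u^{\eps,\nu}\to u$ in law. Along a further subsequence, $(u^{\eps,\nu},\Theta^\eps)\to(u,\Theta)$ in law, with $\Theta$ uniform. Inequality \eqref{mainest} defines a closed subset of $C([0,1];L^2_{\rm loc})\times\T$. So \eqref{prelimit} and the portmanteau theorem give (ii).

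The map $\theta\mapsto U_k^\theta(0)$ is continuous on $\T$. It is injective, by backward uniqueness of smooth Euler solutions and \eqref{orb1}. It depends only on $N(k)$. By compactness, after a last enlargement of $k_*$,
\begin{equation}\label{separate}
|\theta-\theta'|\ge\frac1{N(k)}\quad\Longrightarrow\quad\|u_k^\theta(t_k)-u_k^{\theta'}(t_k)\|\ge\frac{4\|u_k\|}{\sqrt{\log k}}.
\end{equation}
By \eqref{mainest} and \eqref{separate}, any minimizer of $\theta\mapsto\|u(t_k)-\sum_{j<k}u_j-u_k^\theta(t_k)\|$ lies within $1/N(k)$ of $\Theta$. Choose measurable minimizers and let $k\to\infty$. This shows that $\Theta$ is a function of $u|_{[0,t]}$ for every $t>0$.

Finally, $\Theta$ and $\Theta+\pi$ have the same law. By \eqref{separate}, the standard deviation of $u_k^\Theta(t_k)$ in $L^2$ is therefore at least $2\|u_k\|/\sqrt{\log k}$. By \eqref{mainest}, that of $u(t_k)$ differs from it by at most $\|u_k\|/\sqrt k$. This gives \eqref{variance} and completes the proof of Theorem \ref{main}. \qed

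\appendix
\section{Mathematical tools}

\subsection{Perturbation of an unstable pair}

\begin{lemma}\label{pert}
Let $\cA_0$ generate a group on a Hilbert space. Assume it is the orthogonal sum of $\operatorname{diag}(\mu,\bar\mu)$, with $\im\mu\ne0$, and of an operator with numerical range in $\{\re\le\delta\}$, where $0\le\delta<\re\mu$. If $\cR$ is bounded and small, then $\cA=\cA_0+\cR$ has simple eigenvalues near $\mu$ and $\bar\mu$. On the complementary spectral subspace its numerical range lies in $\{\re\le\delta+C\|\cR\|\}$. If $\cA_0\mathsf f=\mu\mathsf f$ and $\|\mathsf f\|=1$, the perturbed eigenpair can be chosen with
\[
|\tilde\mu-\mu|+\|\tilde{\mathsf f}-\mathsf f\|\le C\|\cR\mathsf f\| .
\]
The constants depend only on $\mu$ and $\delta$.
\end{lemma}

\begin{proof}
The resolvent of $\cA_0$ is bounded on small circles around $\mu$ and $\bar\mu$. By a Neumann series, the Riesz projections of $\cA$ are within $C\|\cR\|$ of those of $\cA_0$, so they have rank one. A unit vector annihilated by both has a component $O(\|\cR\|)$ along the unperturbed eigenvectors. This gives the bound on the numerical range. Let $\tilde{\mathsf f}$ be the Riesz projection of $\mathsf f$, and integrate
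\[
(p-\cA)^{-1}\mathsf f=(p-\mu)^{-1}\big(\mathsf f+(p-\cA)^{-1}\cR\mathsf f\big)
\]
over the circle to bound $\tilde{\mathsf f}-\mathsf f$. Finally, $(\tilde\mu-\mu)\tilde{\mathsf f}$ is the Riesz projection of $\cR\mathsf f$.
\end{proof}

\subsection{Stochastic inequalities}

\begin{lemma}\label{mart}
{\rm(a)} Let $\mathcal M$ be a real continuous local martingale with $\mathcal M_0=0$ and $\langle\mathcal M\rangle\le1$. For $0<\delta<1$ and $x\ge1$,
\[
\mathbb P\big(\exists\tau:\ |\mathcal M_\tau|>x(\langle\mathcal M\rangle_\tau+\delta)^{1/2}\big)\le C\log(2/\delta)\,e^{-x^2/4}.
\]
{\rm(b)} Let $\mathcal S$ be a strongly continuous semigroup on a Hilbert space, with $\|\mathcal S(\tau)\|\le C_1$. Let $(G_i)$ be progressively measurable with $\sum_i\|G_i\|^2\le\zeta^2$. Then
\[
\E\sup_{\tau\le T}\Big\|\sum_i\int_0^\tau\mathcal S(\tau-\tau')G_i\,\dif W^i_{\tau'}\Big\|^4\le C(C_1)\,T^2\zeta^4 .
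\]
\end{lemma}

\begin{proof}
For (a), represent $\mathcal M$ as a time-changed Brownian motion. On each range $2^j\delta\le\langle\mathcal M\rangle+\delta\le2^{j+1}\delta$, the exponential maximal inequality bounds the probability by $2e^{-x^2/4}$. Part (b) is the maximal inequality given by the factorization method \cite[Chapter 7]{DZ}. The dependence on $T$ follows by rescaling time.
\end{proof}

\end{document}
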